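\documentclass[conference,onecolumn]{IEEEtran}
\usepackage{amssymb,amsfonts,amsmath,cite}
\newtheorem{theorem}{\textbf{Theorem}}[section]
\newtheorem{lemma}{\textbf{Lemma}}[section]
\newtheorem{proposition}{\textbf{Proposition}}[section]
\newtheorem{remark}{\textbf{Remark}}[section]
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\mmse}{\mathrm{mmse}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tp}{^{\intercal}}

\begin{document}
\title{The Hard Phase of Linear Estimation\\ Beyond i.i.d. Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The replica formula for linear estimation has a hard phase, in which message passing stops at an error larger than the Bayes error. It is conjectured that no efficient algorithm does better, whatever the spectrum of the measurement matrix. We prove this conjecture for polynomial estimators whose coefficients are arbitrary functions of the matrix, at all but countably many signal to noise ratios. For every right-rotationally invariant ensemble with a bounded limiting spectrum, improving on vector approximate message passing requires a degree proportional to the dimension $n$. For bounded signals this order is optimal. We also prove a lower bound of degree $n^{\zeta}$, with $\zeta>0$ universal, which needs no rotational invariance. It covers subsampled Fourier and Hadamard matrices with random column signs, noiseless measurements and, for symmetric priors, explicit deterministic matrices.
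\end{abstract}

\medskip
Compressed sensing, multiuser detection and high-dimensional regression all ask for a vector to be recovered from linear measurements. In the Bayesian version of the problem the signal $X\in\RR^n$ has i.i.d. entries with law $P_0$. We assume that $P_0$ is sub-Gaussian and not a point mass, and we write $\rho$ for its second moment. The data are a matrix $\Phi\in\RR^{m\times n}$ and the vector
\begin{equation}\label{model}
Y=HX+Z,\qquad H=\sqrt{\lambda/n}\,\Phi ,
\end{equation}
where $\lambda>0$, the noise $Z$ is standard Gaussian, and $\Phi,X,Z$ are independent. We let $n\to\infty$.

One wants to know how much information $Y$ carries about $X$, and how much of it can be extracted efficiently. Barbier, Macris, Maillard and Krzakala \cite{BMMK} answered the first question for a class of correlated matrices. They also pointed to the second: there is a ``hard'' region in which message passing is suboptimal and nothing better is known. We show that this region is a barrier for all low-degree polynomials, both for general rotationally invariant ensembles and for structured matrices of the kind used in practice.

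\section{Results and related works}

Let $R=\frac1n\Phi\tp\Phi$ and $\tau=\frac1n\tr$. Throughout, $\|R\|$ is bounded by a constant with probability tending to one, and the spectral distribution of $R$ converges in probability to a law $\nu\neq\delta_0$. Let $\mmse(r)$ be the minimum mean-square error (MMSE) for a scalar of law $P_0$ in Gaussian noise of variance $1/r$. Define
\begin{equation}\label{SE}
\gamma(r)=\frac1{\mmse(r)}-r>0,\qquad
\Psi(r)=\Big(\int\frac{d\nu(t)}{\lambda t+\gamma(r)}\Big)^{-1}-\gamma(r).
\end{equation}
The map $\Psi$ is positive, bounded, continuous and nondecreasing. It is the \emph{state evolution} of orthogonal, or vector, approximate message passing (VAMP) \cite{MaPing,VAMP,Takeuchi}. In terms of the R-transform of $\nu$, the equation $r=\Psi(r)$ reads $r=\lambda\mathcal R(-\lambda E)$ with $E=\mmse(r)$. Its solutions are therefore the critical points of the replica symmetric potential of \cite{BMMK}. The replica method predicts that the critical point of least potential gives the Bayes error, whereas VAMP stops at the first one. Set
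\[
r_{\rm alg}=\min\{r:\Psi(r)=r\},\quad r_*=\inf\{r:\Psi(r)<r\},\quad
E_{\rm alg}=\mmse(r_{\rm alg}),\quad E_*=\mmse(r_*).
\]
Since $\Psi$ increases strictly with $\lambda$, we have $r_{\rm alg}(\lambda)\le r_*(\lambda)\le r_{\rm alg}(\lambda')$ for $\lambda<\lambda'$. Hence $E_*=E_{\rm alg}$ for all but countably many $\lambda$.

The conjecture is that no polynomial-time estimator has an asymptotic error below that of VAMP; see \cite[Remark 3.8]{TYR}. We study it through the degree-$D$ error
\[
\cE_D(\Phi)=\min_{\deg f\le D}\ \frac1n\EE\big[\,|f(Y)-X|^2\,\big|\,\Phi\big],
\]
where $f:\RR^m\to\RR^n$ ranges over polynomial maps. The minimum is taken after $\Phi$ is fixed, so the matrix may be preprocessed without limit. In particular, all polynomials of degree $D$ in the pair $(\Phi,Y)$ are allowed.

\subsection{Main results}
We call $R$ \emph{flat} if for every integer $k\geq1$ and every $\beta>0$, with probability tending to one,
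\[
\max_{i,l}\big|(R^k)_{il}-\tau(R^k)\delta_{il}\big|\le n^{-1/2+\beta}.
\]
We call it \emph{sign-invariant} if $\Sigma R\Sigma$ has the law of $R$ for every diagonal matrix $\Sigma$ of signs.

\begin{theorem}[Flat matrices]\label{thm:flat}
There is a universal constant $\zeta>0$ with the following property. Assume that $R$ is sign-invariant or that $P_0$ is symmetric.
\begin{enumerate}
\item If $R$ is flat, then $\liminf_n\EE\,\cE_{n^\zeta}(\Phi)\ge E_*$.
\item Consider instead noiseless measurements $Y=\Phi X$. If the projector $\Pi$ onto the row space of $\Phi$ is flat and $\tau(\Pi)\to\alpha$, then $\liminf_n\EE\,\cE_{n^\zeta}(\Phi)\ge\mmse(r)$ for every $r$ such that $\alpha<r\,\mmse(r)$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Rotationally invariant matrices]\label{thm:haar}
In model \eqref{model}, assume that $\Phi U$ has the law of $\Phi$ for every orthogonal $U$. For every $\varepsilon>0$ there is $c>0$ such that $\liminf_n\EE\,\cE_{cn}(\Phi)\ge E_*-\varepsilon$.
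\end{theorem}

The next statement shows that the value of the error in both theorems, and the order of the degree in the second, cannot be improved in general.

\begin{proposition}[Upper bounds]\label{prop:upper}
Consider model \eqref{model}.
\begin{enumerate}
\item Under the hypotheses of Theorem~\ref{thm:flat}(1), $\lim_{D\to\infty}\limsup_n\EE\,\cE_D(\Phi)\le E_{\rm alg}$.
\item If $P_0$ has compact support and $0<\lambda'<\lambda$, there is $C$ such that $\EE\,\cE_{Cn}(\Phi)$ is at most the Bayes error per coordinate at $\lambda'$, plus $o(1)$.
\end{enumerate}
\end{proposition}

Thus, for all but countably many $\lambda$,
\[
\lim_{n\to\infty}\EE\,\cE_{D_n}(\Phi)=E_{\rm alg}
\]
whenever $1\ll D_n\le n^\zeta$ in the flat case, and whenever $1\ll D_n\ll n$ in the rotationally invariant case.

\begin{remark}[Examples of flat matrices]
Right-rotationally invariant ensembles, including those of \cite{BMMK}, are sign-invariant, and $R$ and $\Pi$ are flat by concentration on the sphere. Now let $U$ be orthogonal with entries $O(n^{-1/2})$, for instance a Hadamard, cosine or real Fourier matrix. If the $t_\mu$ are bounded, nonnegative and i.i.d., then $R=U\tp\mathrm{diag}(t)U$ is flat by Hoeffding's inequality. The choice $t_\mu\in\{0,1\}$ is random subsampling, and random column signs give sign-invariance. Finally, with $U$ of size $n/2$, the deterministic matrix $\Phi=\sqrt{n/2}\,[I,U]$ has a flat projector as its $R$.
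\end{remark}

\begin{remark}[A hard region common to all spectra]
If $m/n\to\alpha<r\,\mmse(r)$, then $\Psi(r)\le\gamma(r)\alpha/(1-\alpha)<r$. Hence $E_*\ge\mmse(r)$ for all $\lambda$ and $\nu$. For uniform $\pm1$ signals $\mmse(r)\ge1-r$, so $E_*\geq1/2$ when $\alpha<1/4$. Yet with standard Gaussian $\Phi$, exhaustive search makes more than $\varepsilon n$ errors with probability at most $2^n(1+\lambda\varepsilon)^{-m/2}$, which tends to zero for large $\lambda$.
\end{remark}

\begin{remark}[Scope]
Low degree is a standard proxy for efficient computation \cite{Wein}, but the theorems do not exclude every polynomial-time algorithm. For example, lattice reduction recovers discrete signals from generic noiseless measurements \cite{ZG}. We have not tried to optimize $\zeta$.
\end{remark}

\subsection{Related works}
The replica formula is due to Tanaka \cite{Tanaka} for i.i.d. matrices and to \cite{TUK,TCVS} for invariant ones. Proofs were given for Gaussian matrices \cite{RP,BMDK}, for products of i.i.d. matrices \cite{BMMK}, and for general spectra at high temperature \cite{LFSW}. Universality of the noiseless threshold of message passing was observed in \cite{ABKZ}. Flat sign-invariant matrices are essentially the semi-random matrices of Dudeja, Lu and Sen, for which state evolution is universal \cite{DLS,DSL,WZF}.

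For Gaussian matrices, message passing is optimal among first-order methods \cite{CMW} and is not beaten by convex penalization \cite{CM}. The latter result was recently extended to invariant matrices \cite{TYR}. The low-degree error was introduced by Schramm and Wein \cite{SchW}. For rank-one matrix estimation in Gaussian noise, Montanari and Wein \cite{MW} identified it with the error of message passing at constant degree. Li \cite{Li} reached growing degree, and Fu, Jones, Sohn and Wein \cite{FJSW} reached degree $o(n)$. The last paper also contains the counterpart of Proposition~\ref{prop:upper}(2) for that model. In those works the noise matrix has independent entries. We know of no earlier low-degree bound that matches state evolution for general invariant, or for deterministic, measurement matrices.

The proof of Theorem~\ref{thm:flat} uses a dual certificate that depends on the signal and on the noise, an idea of Sohn and Wein \cite{SohnW}. Its norm is a sum over diagrams similar to those of \cite{DLS,WZF}. Here the diagrams have polynomial size, so we need a gain that is exponential in their number of defects. The proof of Theorem~\ref{thm:haar} is different: it uses representation theory to trade one step of state evolution for two units of degree in the Haar matrix. It begins by revealing a few coordinates of the signal, a device familiar from \cite{Montanari}.

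\section{Proof for flat matrices by a tree expansion}

\subsection{Two identities behind state evolution}
Fix $r>0$ and write $\gamma=\gamma(r)$. In this subsection $X\sim P_0$ is a scalar and $W\sim\mathcal N(0,1/r)$ is independent of it. Let $\hat X=\EE[X|X+W]$ and $e=X-\hat X$. Then $\EE e^2=\EE eX=-\EE eW=\mmse(r)$. Therefore $\Theta=rW+e/\mmse(r)$ satisfies, for every polynomial $g$,
\begin{equation}\label{Theta}
\EE\,\Theta g(X+W)=\EE g'(X+W),\quad \EE\,\Theta X=1,\quad \EE\,\Theta=\EE\,\Theta W=0,\quad \EE\,\Theta^2=\gamma .
\end{equation}
Expand $\Theta=\sum_jc_j(X)\mathsf H_j$ and $\hat X=\sum_j\hat c_j(X)\mathsf H_j$ in the Hermite polynomials $\mathsf H_j=r^{j/2}\mathrm{He}_j(\sqrt rW)$. Then
\begin{equation}\label{norms}
\EE c_0=\EE c_1=0,\qquad\sum_jj!\,r^j\,\EE c_j^2=\gamma,\qquad\sum_jj!\,r^j\,\EE\hat c_j^2=\rho-\mmse(r).
\end{equation}
Every polynomial $F$ can be written $F(x)=\EE g(x+W)$, and then $F^{(j)}(x)=\EE\,\mathsf H_jg(x+W)$. Hence
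\begin{equation}\label{stein}
\EE F'(X)=\sum_j\EE\,c_j(X)F^{(j)}(X),\qquad \EE\,XF(X)=\sum_j\EE\,\hat c_j(X)F^{(j)}(X).
\end{equation}

The second identity concerns the spectrum. A direct computation shows that $a(t)=(\lambda t-\Psi(r))/(\lambda t+\gamma)$ satisfies
\begin{equation}\label{spec}
\int a\,d\nu=0,\qquad\int\big[\gamma a^2+\lambda t(1-a)^2\big]d\nu=\Psi(r).
\end{equation}

\subsection{The dual certificate}
If $P_0$ is symmetric, multiplying the columns of $\Phi$ by random signs does not change $\cE_D$. We may therefore assume sign-invariance.

For part (1) it suffices to prove the lower bound $\mmse(r)$ for each $r$ with $\Psi(r)<r$. Replace $a$ by a close polynomial approximation, and set $A=a(R)-\tau(a(R))I$ and $M=\lambda R(I-A)^2$. For part (2) set $A=(\Pi-\tau(\Pi)I)/(1-\tau(\Pi))$ and $M=0$. In that case $\Phi(I-A)=0$ and $\gamma\tau(A^2)\to\gamma\alpha/(1-\alpha)<r$.

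Write $B^\circ=B-\tau(B)I$, and let $\beta=10^{-5}$ and $\omega=n^{-1/2+\beta}$. In both cases there are constants $\bar a,\bar b>0$ with $\gamma\bar a+\bar b\le r$ such that, with probability tending to one,
\begin{equation}\label{good}
\tau(A^2)+\omega\le\bar a,\qquad\tau(M)\le\bar b,\qquad A,\ (A^2)^\circ,\ M^\circ\text{ have entries at most $\omega$ in absolute value},
\end{equation}
and all these matrices have bounded operator norm. We work on this event, which is invariant under sign changes. We also assume $(2D+1)\omega<1$.

Fix a site $i\in\{1,\dots,n\}$. We shall construct $u=u(X,Z)$ such that $\EE X_if(Y)=\EE uf(Y)$ for every scalar polynomial $f$ of degree at most $D$, all expectations being conditional on $\Phi$. This implies
\begin{equation}\label{dual}
\EE(f(Y)-X_i)^2=\rho-2\EE uf+\EE f^2\ge\rho-\EE u^2 .
\end{equation}

A \emph{shape} is a finite rooted tree with ordered children, made of \emph{vertices} and \emph{tips}. The root is a vertex, a vertex $v$ has $j_v\ge0$ children, and tips have none. Each non-root vertex is marked or unmarked, and unmarked ones have $j_v\ge2$. We attach to $v$ the function $\phi_v=\hat c_{j_v}$ if it is the root, $\phi_v=c_{j_v}-\EE c_{j_v}$ if it is marked, and $\phi_v=\EE c_{j_v}$ if it is unmarked.

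A \emph{tree} is a shape whose edges may be subdivided by \emph{links}, each of which points to a vertex of the shape. Vertices and links are called \emph{points}. A labelling $\ell$ gives distinct sites to the vertices and the site $i$ to the root. A link has the site of the vertex it points to, and a tip has the site of its parent.

\begin{lemma}[Certificate]\label{lem:cert}
One can take
\begin{equation}\label{u}
u=\sum_{T}\sum_\ell\ \prod_{\text{vertices }v}\phi_v(X_{\ell_v})\prod_{\text{edges }vw\text{ between points}}A_{\ell_v\ell_w}\ :\!\prod_{\text{tips }w}\big(Z\tp H(I-A)e_{\ell_w}\big)\!:\,,
\end{equation}
where the colons denote the Wick product and $T$ ranges over a set of trees with at most $2D+1$ vertices and $D$ tips. The series converges absolutely in $L^2$. In the noiseless case there are no tips.
\end{lemma}
\begin{IEEEproof}
Regard $f(Y)$ as a polynomial in $(X,Z)$. Let $d_l=\partial/\partial X_l$ and $d(v)=\sum_lv_ld_l$. Apply the second identity in \eqref{stein} to the variable $X_i$. This creates the root, with $j$ open edges, each standing for a derivative $d_i$ acting on $f$. Treat the open edges one at a time, in depth-first order, using
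\[
d_l=d\big((I-A)e_l\big)+\sum_{k\text{ used}}A_{lk}d_k+\sum_{k\text{ unused}}A_{lk}d_k ,
\]
where a site is used if it carries a vertex. The first term closes the edge with a tip. The second creates a link, and we apply the same formula again to $d_k$. This repetition converges absolutely because $\sum_{k\text{ used}}|A_{lk}|<1$. In the third term no factor $\phi_v$ depends on $X_k$. The first identity in \eqref{stein} then creates a marked or unmarked vertex at $k$, with its own open edges.

A term vanishes once the total number of marked vertices, tips and open edges exceeds $D$. Indeed, tips and open edges lower the degree of $f$, and marked vertices are centered functions of distinct coordinates. This total never decreases, and each new vertex with $j\ge1$ increases it. Non-root vertices with $j=0$ are marked. So nonzero terms have at most $2D+1$ vertices, and the process ends. Gaussian integration by parts in $Z$ turns the derivatives at the tips into the Wick product. Without noise these derivatives vanish, since $\Phi(I-A)=0$.
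\end{IEEEproof}

\subsection{Diagrams and their cores}
By Wick's formula, $\EE u^2$ is a sum over \emph{diagrams}. A diagram consists of two trees $T,T'$, a bijection between their tips, and a partial bijection between their vertices that records which ones share a site. Matched objects are called \emph{partners}.

A \emph{node} is the set of all points at one site. The nodes form a connected multigraph. Its edges are the edges between points of $T$ or of $T'$, which carry the matrix $A$, and one \emph{cross edge} carrying $M$ for each pair of partner tips. The \emph{value} of the multigraph is the sum of the product of the matrix entries over all injective labellings of the nodes, with the root node at $i$.

The value is multiplied by an expectation over $X$, of size at most $\prod_{v\in T\cup T'}\|\phi_v\|_{L^2}$. This expectation is zero unless every marked vertex has a marked partner. Averaging over the signs in $R\mapsto\Sigma R\Sigma$ removes every diagram with a node of odd degree. We simplify each remaining diagram by applying the following rules, in a fixed order, for as long as possible.

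\emph{Rule 1.} Take a cross edge that is not yet \emph{frozen}, with matrix $B$. If it joins distinct nodes, replace $B$ by $B^\circ$ and freeze it; the value is unchanged. If it is a loop, split the value into two terms. In the first the loop is \emph{deleted} and leaves a factor $\tau(B)$. In the second it is frozen, with matrix $B^\circ$.

\emph{Rule 2.} Take a non-root node of degree two. As shown below, it consists of two partner vertices, and its edges lead to their parents, at sites $l,l'$ say. Summing over its site gives $(A^2)_{ll'}-\sum_xA_{l\ell_x}A_{\ell_xl'}$, where $x$ ranges over the other nodes. In the first term the node is \emph{removed} and the parents are joined by a new cross edge carrying $A^2$. In the other terms it is \emph{merged} into $x$.

The rules keep all degrees even, and every remaining non-root point keeps the edge to its parent. A node containing points of only one tree still has its original degree. Its vertex is unmarked and so contributes at least three to that degree, and each link contributes two. Consequently:
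\begin{equation}\label{star}
\text{a node of degree at most four that meets only one tree is a single vertex of degree four.}
\end{equation}
A non-root node of degree two therefore has exactly one point from each tree. Neither is a link, since a link shares its node with a vertex of its own tree. They are partners, since a merge produces at least three points. This justifies Rule 2.

Each resulting term is a product of scalar factors and the value of a multigraph that we call its \emph{core}. In a core all matrix entries are at most $\omega$ in absolute value, and all non-root nodes have degree at least four.

\subsection{The value of a core}
Call a node \emph{light} if it is not the root and has degree four, and \emph{heavy} otherwise. An edge is \emph{simple} if it is the only edge between two distinct nodes. A light node with no simple edge is \emph{passive}. Since the core is connected, the passive nodes form \emph{strings}: paths in which neighbours are joined by double edges. Each string is attached to non-passive nodes by at least two edges.

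A double edge is \emph{mixed} if it consists of one edge of $T$ and one of $T'$. A node is \emph{regular} if it is interior to a string, lies between two mixed double edges, and contains exactly one point of each tree. These points are then partner vertices. Let $p$ be the total degree of the irregular nodes, including the root, and let $q$ be the number of regular nodes.

\begin{lemma}[Strings]\label{lem:string}
A string contains at most $12$ irregular nodes.
\end{lemma}
\begin{IEEEproof}
Suppose that two double edges of the string contain no edge of $T$. The nodes between them contain no point of $T$, because $T$ connects all its points to the root. By \eqref{star} they are single vertices of $T'$. Two adjacent such nodes would be joined by two edges of the tree $T'$, which is impossible. So at most two double edges contain no edge of $T$, and likewise for $T'$. Thus all but $10$ nodes are interior and lie between mixed double edges.

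If such a node contains two points of $T$, then both of its $T$-edges lead to parents. This cannot happen at two nodes of one string, because a path towards the root would be trapped between them. The same holds for $T'$.
\end{IEEEproof}

\begin{lemma}[Core bound]\label{lem:core}
The value of a core is at most $\bar a^{\,q}(CD^2n^{-\beta})^p$ in absolute value.
\end{lemma}
\begin{IEEEproof}
Let $h$ be the total degree of the heavy nodes, $s$ the number of light non-passive nodes, and $V$ the number of irregular non-root nodes. There are at most $(h+4s)/2$ strings, so Lemma~\ref{lem:string} gives $p\le25(h+4s)$. Also $p-4V\ge h/3$.

We first ignore cancellations. Bound by $\omega$ every edge that touches an irregular node. Since $\sum_kA_{lk}^2\le\bar a$, a maximal run of $q'$ regular nodes contributes at most $n\omega^4\bar a^{\,q'-1}$, and it uses four units of $p$. An edge between irregular nodes contributes $\omega$ and uses two units. This gives the bound
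\begin{equation}\label{trivial}
\bar a^{\,q}C^pn^{V-p/4+\beta p}\le\bar a^{\,q}C^pn^{\beta p-h/12}.
\end{equation}

Next, at least $(s-h)/2$ simple edges join two light nodes. Choose greedily $k\ge(s-h)/64$ of them such that endpoints of different chosen edges are distinct and non-adjacent. Fix the sites of all other nodes. After extracting the factors $\omega$ of the unchosen edges at their endpoints, the sum over the $2k$ endpoints has the form
\[
\sum_{l_1,l'_1,\dots,l_k,l_k'\text{ distinct}}\ \prod_{b=1}^kf_b(l_b)\,(B_b)_{l_bl_b'}\,g_b(l'_b),\qquad|f_b|,|g_b|\le1 .
\]
Remove the distinctness constraint by M\"obius inversion on partitions. The absolute values of the coefficients add up to $(2k)!$. Each term factors over the components of a multigraph with $k$ edges. A component with one edge contributes at most $Cn$, by the bound on $\|B_b\|$. A component with $e\ge2$ edges contributes at most $n^{e+1}\omega^e\le n^{(1+\beta)e}$.

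So the sum is at most $(2k)!(Cn^{1+\beta})^k$, where \eqref{trivial} allowed $(n^2\omega)^k$. As $2k\le4D+2$, we gain a factor $(CD^2n^{-1/2})^k$. Finally $k\le p$ and $h/12+k/2\ge(h+4s)/512\ge2\beta p$.
\end{IEEEproof}

\subsection{Summing the diagrams}
For a shape $T$ with $n_T$ non-root vertices and $m_T$ tips, put
\[
T!=\prod_vj_v!\,,\qquad w(T)=\bar a^{\,n_T}\,\bar b^{\,m_T}\,T!\prod_v\|\phi_v\|_{L^2}^2 .
\]
By \eqref{norms} and induction on the height, the total weight of everything that can hang from one edge is at most $\bar b+\bar a\gamma\le r$. Hence
\begin{equation}\label{GW}
\sum_{\text{shapes }T}w(T)\le\rho-\mmse(r).
\end{equation}

Consider a term whose core has parameter $p$. A deleted cross edge gives a factor at most $\bar b$ for a pair of tips, or at most $\bar a$ for a pair of removed vertices. Lemma~\ref{lem:core} gives a factor $\bar a$ for each regular pair. Every other tip or non-root vertex corresponds to an edge-end at an irregular node, so there are at most $p$ of them. The term is therefore at most
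\begin{equation}\label{term}
(CD^2n^{-\beta})^p\sqrt{\frac{w(T)w(T')}{T!\,T'!}}\le(CD^2n^{-\beta})^p\cdot\frac12\Big(\frac{w(T)}{T'!}+\frac{w(T')}{T!}\Big).
\end{equation}

\begin{lemma}[Counting]\label{lem:count}
Fix the shape of $T$. The sum of $1/T'!$ over all terms with parameter $p$ is at most $(CD)^{13p}$. The same holds with $T$ and $T'$ exchanged.
\end{lemma}
\begin{IEEEproof}
Each link, frozen loop and merge leaves an edge-end at an irregular node, so there are at most $p$ of them in total. A term is determined by its diagram and the list of its frozen loops and merges. A diagram thus yields at most $(CD)^{2p}$ terms with parameter $p$.

Call an edge of either shape \emph{copied} if the partners of its ends are adjacent in the other shape. Take an edge with no link. If it survives in the core and joins two regular nodes, it is copied. If it became half of a deleted cross edge whose other end is a vertex, it is also copied. Indeed, merged vertices have no remaining children, so the two ends of that loop shared a site from the start. In all other cases the edge leaves an edge-end at an irregular node, or it was deleted together with the edge below a link. Hence at most $3p$ edges of each shape are not copied.

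Up to the order of children, the shape of $T'$ and the partner relation are therefore obtained from $T$ by removing at most $3p$ edges and adding at most $3p$ edges. This gives $(CD)^{9p}$ choices. The marks are determined by the partners. Placing the links and their pointers gives $(CD)^{2p}$ choices. Finally there are $T'!$ ways to order the children.
\end{IEEEproof}

By \eqref{GW}, \eqref{term} and Lemma~\ref{lem:count}, the average of $\EE u^2$ over the signs is at most
\[
\big(\rho-\mmse(r)\big)\sum_{p\ge0}(CD^{15}n^{-\beta})^p .
\]
For $D\le n^\zeta$ with $\zeta=\beta/16$, this tends to $\rho-\mmse(r)$, uniformly in $i$. Together with \eqref{dual}, this proves Theorem~\ref{thm:flat}.

\section{Proof for invariant matrices by induction on the degree}

\subsection{Pinned estimation problem}
In this section $P_0$ has compact support. Fix $\delta\in(0,1/2)$ and a set $S$ of \emph{pinned} sites with $\delta n+1\le|S|\le2\delta n$. The signal has $X_i=0$ on $S$ and i.i.d. entries of law $P_0$ elsewhere. Let $\Lambda$ be a deterministic diagonal matrix with entries in $[\kappa_-,\kappa_+]\subset(0,\infty)$. We observe a Haar orthogonal matrix $O$ and
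\[
Y=X+\xi,\qquad\xi=O\tp\Lambda^{1/2}Z ,
\]
where $Z$ is standard Gaussian in $\RR^n$ and $O,X,Z$ are independent. Let $V_d=V_d(S)$ be the space of random variables $f(O,Y)$, with $f$ a polynomial of degree at most $d$ in $O$ and at most $D$ in $Y$. For $d<0$ set $V_d=\{0\}$. Norms and inner products are those of $L^2$, summed over components in the case of vectors. For a fixed $r>0$, put $\bar m=(1-2\delta)\mmse(r)$ and $\bar\gamma=1/\bar m-r$.

\begin{proposition}\label{prop:pinned}
Suppose that a diagonal matrix $\mathsf a$ of bounded norm satisfies
\begin{equation}\label{super}
\tau(\mathsf a)=0,\qquad\bar\gamma\,\tau(\mathsf a^2)+\tau\big((I-\mathsf a)^2\Lambda^{-1}\big)\le r_0<r .
\end{equation}
If $|S|+1\le2\delta n-D$, then every $f\in V_D^n$ satisfies $\frac1n\|f-X\|^2\ge\bar m-o(1)$.
\end{proposition}

\emph{Conventions.} In this section $o(1)$ tends to zero as $D/n\to0$, uniformly in $S$, $d\le D$ and the polynomials involved. The quantities $P_0,\delta,\kappa_\pm,r_0,r$ and the bound on $\|\mathsf a\|$ are fixed, and $D\ge1$. A variable has \emph{low degree} if it is a polynomial of degree $O(D)$ in $(O,X,Z)$. All variables below are of this kind. For operators, $\approx$ means that the difference has norm $o(1)$ on such variables.

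\subsection{Useful tools from representation theory}
We use the following facts about $O(k)$, for partitions $\sigma$ whose size $|\sigma|$ is small compared with $k$ \cite{GW}.
\begin{enumerate}
\item The irreducible representation of type $\sigma$ occurs in $(\RR^k)^{\otimes|\sigma|}$, and $(\RR^k)^{\otimes d}$ contains only types of size at most $d$. By the Peter--Weyl theorem, a function on $O(k)$ is a polynomial of degree at most $d$ if and only if its types under right translation have size at most $d$.
\item Let $L_{il}$ represent $e_le_i\tp-e_ie_l\tp$. The Casimir operator $\Delta=-\sum_{i<l}L_{il}^2$ acts on type $\sigma$ as $(k-1)|\sigma|+2\sum_{\square\in\sigma}c(\square)$. Here $c(\square)$ is the column index of the box minus its row index.
\item Tensoring with $\RR^k$ adds or removes one box. Restricting to $O(k-1)$ gives only types contained in $\sigma$.
\end{enumerate}

A $k$-tuple $h$ of elements of a representation can be decomposed by the type of its entries. It can also be decomposed by its \emph{total type}, for the action that rotates the index as well. The two decompositions commute. Define
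\[
(\Omega h)_l=\sum_iL_{il}h_i .
\]
The total Casimir operator is $\Delta+(k-1)-2\Omega$. Hence, for types of size $O(D)$, the eigenvalues of $\Omega$ are
\begin{equation}\label{clusters}
k-1+O(D)\ \text{ where the total type has one box fewer},\qquad O(D)\ \text{ where it has one box more}.
\end{equation}

\subsection{Operator relations}
Let $O(n)$ act unitarily by $O\mapsto OU$, with $X$ and $Z$ fixed. From now on $L_{il}$ and $\Omega$ refer to this action. Put $P=\Omega/(n-1)$ and $Q=1-P$. These operators are self-adjoint, and $P^2\approx P$ by \eqref{clusters}.

For a scalar $\psi$ and a vector $h$ of low degree, the Casimir formula and the Hermite and Efron--Stein decompositions give
\begin{equation}\label{bern}
\begin{gathered}
\frac1n\sum_{i,l}\|L_{il}\psi\|^2+\|\nabla_Z\psi\|^2+\sum_i\|\psi-\EE_{X_i}\psi\|^2\le CD\|\psi\|^2,\\
\|Z\cdot h-\nabla_Z\cdot h\|^2\le CD\|h\|^2,\qquad\|\psi Z\|^2\le Cn\|\psi\|^2 .
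\end{gathered}
\end{equation}
On $V_d$ write $\partial_i=\partial/\partial Y_i$ and $\dv h=n^{-1/2}\sum_i\partial_ih_i$. There $\nabla_Z=\Lambda^{1/2}O\nabla_Y$, so $\|\nabla_Yf\|^2\le CD\|f\|^2$. Let $L^O_{il},P^O,Q^O$ be the operators obtained from the action $O\mapsto OU$ with $Y$ fixed. That action is not unitary, but it preserves $V_d$. The chain rule gives
\begin{equation}\label{chain}
L_{il}=L^O_{il}+\xi_l\partial_i-\xi_i\partial_l\qquad\text{on }V_d .
\end{equation}
For a bounded deterministic diagonal matrix $B$, define bounded maps from scalars to vectors by
\[
J\psi=n^{-1/2}\psi X,\qquad\iota_B\psi=n^{-1/2}\psi\,O\tp BZ,\qquad\iota_\pm=\iota_{\Lambda^{\pm1/2}} .
\]

\begin{lemma}[Relations]\label{lem:rel}
Let $B,B'$ be bounded deterministic diagonal matrices.
\begin{enumerate}
\item $PBP\approx\tau(B)P$ and $Q(O\tp BO)Q\approx\tau(B)Q$.
\item $\iota_B^*\iota_{B'}\approx\tau(BB')$, $Q\iota_B\approx0$ and $PJ\approx0$.
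\item On $V_{D+2}^n$, $\dv\approx\iota_-^*$ and $Q^O\approx Q+\iota_+\iota_-^*$.
\item If $b=n^{-1/2}(L_{il}f)_{l\le n}$ for some $i$, then $\|Qb\|=o(\|b\|+\|f\|)$.
\item If $h\in V_D^n$ and $\psi\in V_D$, then $\|\psi\|\le C\|h+J\psi\|$.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
(1) The relation $[L_{il},L_{ki}]=L_{kl}-\delta_{ik}L_{il}-\delta_{il}L_{ki}$ gives
\begin{equation}\label{bochner}
(\Omega B\Omega h)_l=\big((\tr B)\Omega h-\Omega Bh-B\Omega h\big)_l+\sum_{i,k}B_{ii}L_{ki}L_{il}h_k .
\end{equation}
Tested against $h'$, the last sum equals $-\sum_{i,k,l}B_{ii}\langle L_{ki}h'_l,L_{il}h_k\rangle$, which is $O(nD)\|h\|\|h'\|$ by \eqref{bern}. This proves the first relation. The same computation applies to the generators $\sum_{i,l}O_{\mu' i}O_{\mu l}L_{il}$, which rotate the rows $\mu,\mu'$ of $O$ in place of its columns. Their operator $\Omega'$ satisfies $\Omega'(Oh)=O(n-1-\Omega)h$ by the Leibniz rule. This gives the second relation.

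(2) For the first claim, apply the second line of \eqref{bern} to $h=\psi BB'Z$. For the others, the Leibniz rule gives $\Omega(\psi v)_l=\psi(\Omega v)_l+\sum_iv_iL_{il}\psi$. We have $\Omega v=(n-1)v$ for $v=O\tp BZ$, and $\Omega v=0$ for $v=X$. In both cases the last sum, as a vector, has norm $O(n\sqrt D)\|\psi\|$.

(3) For the first claim, apply the second line of \eqref{bern} to $\Lambda^{-1/2}Oh$. For the second, \eqref{chain} gives $(\Omega h-\Omega^Oh)_l=\sqrt n\,\xi_l\dv h-\sum_i\xi_i\partial_lh_i$. The last sum has norm $O(\sqrt{nD})\|h\|$.

(4) Put $v=\sqrt n\,b=\Omega(fe_i)$. Use \eqref{bochner} with $B=I$ and $h=fe_i$, and then antisymmetry in $k,l$:
\[
\langle v,\Omega v\rangle-(n-2)\|v\|^2=-\sum_{k,l}\langle L_{ik}L_{il}f,L_{kl}f\rangle=-\frac12\sum_{k,l}\langle[L_{ik},L_{il}]f,L_{kl}f\rangle=O(nD)\|f\|^2 .
\]
Thus $\langle b,Qb\rangle=o(\|b\|^2+\|f\|^2)$, and $Q^2\approx Q$ finishes the argument.

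(5) Realize $\xi$ as $\sqrt{\kappa_-}\,G+\xi'$, with $G$ standard Gaussian and independent of $(O,X,\xi')$. Let $\psi_i$ be the average of $\psi$ over $(X_i,G_i)$. The Efron--Stein decomposition gives $\sum_i\|\psi-\psi_i\|^2\le D\|\psi\|^2$. Since $h_i$ depends on that pair only through $X_i+\sqrt{\kappa_-}G_i$, we have $\|\sqrt nh_i+\psi_iX_i\|^2\ge\mmse(1/\kappa_-)\|\psi_i\|^2$ for $i\notin S$. Now sum over $i$.
\end{IEEEproof}

\subsection{Lowering the degree}
Let $A=O\tp\mathsf aO$. Multiplication by $A$ raises the degree in $O$. The next lemma shows that the part of the product that matters can be approximated at a strictly lower degree.

\begin{lemma}[Descent]\label{lem:descent}
For $d\le D$ and $h\in V_d^n$ there is $h_1\in V_{d-2}^n$ with $\|h_1-Q^OAh\|=o(\|h\|)$.
\end{lemma}
\begin{IEEEproof}
Parts (1)--(3) of Lemma~\ref{lem:rel}, with $A\iota_B=\iota_{\mathsf aB}$ and $\tau(\mathsf a)=0$, give $(Q^O)^2\approx Q^O$ on $V_{d+2}^n$ and $Q^OAQ^O\approx0$ on $V_d^n$. By \eqref{clusters}, $P^O$ is diagonalizable on $V^n_{d+2}$ with eigenvalues close to $0$ or $1$. Its spectral projection for the eigenvalues close to $1$ is
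\[
\hat P=\tfrac12+(P^O-\tfrac12)\big(1+4((P^O)^2-P^O)\big)^{-1/2}.
\]
The binomial series shows that $\hat P\approx P^O$. Hence $h_1=(1-\hat P)A\hat Ph$ is within $o(\|h\|)$ of $Q^OAh$.

For the action with $Y$ fixed, the total types of $\hat Ph$ have size at most $d-1$. Multiplication by $A$ commutes with the total action, so the same is true of $A\hat Ph$. Finally, $1-\hat P$ keeps the components whose entries have one box fewer than the total type. The entries of $h_1$ thus have types of size at most $d-2$, which means that $h_1\in V_{d-2}^n$.
\end{IEEEproof}

\subsection{The scalar step}
For a site $i$, let $S_i=S\setminus\{i\}$ and $s=|S_i|\ge\delta n$. The groups $O(S_i\cup\{i\})\supset O(S_i)$ act unitarily on low-degree variables by $O\mapsto OU$. On the component where their types are $\sigma\supset\sigma'$, define the \emph{level} $N_i=|\sigma|-|\sigma'|$. Let $E_i$ be the projection onto level zero. The difference of the two Casimir operators is $sN_i+|\sigma'|+2\sum_{\sigma/\sigma'}c(\square)$. Hence
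\begin{equation}\label{level}
\frac12\langle f,N_if\rangle\le\frac1s\sum_{l\in S_i}\|L_{il}f\|^2=(1+o(1))\langle f,N_if\rangle+o(\|f\|^2).
\end{equation}
If $i\in S$, these groups fix $X$. They then send $f(O,Y)$ to $f(OU,U\tp Y)$, and so they preserve $V_d$. Fix $r_1\in(r_0,r)$. Our induction hypothesis is
\[
\mathcal H(d,S):\qquad\|\partial_if\|^2\le r_1k\|f\|^2\quad\text{whenever $i\in S$, $f\in V_d(S)$, $k\ge1$ and $N_if=kf$.}
\]

\begin{lemma}[Comparison with a Gaussian channel]\label{lem:osc}
Assume $\mathcal H(d,S)$. For $i\in S$, $f\in V_d$ and $\chi$ of low degree,
\begin{equation}\label{osc}
\sum_{p\ge0}\frac{\|E_i\partial_i^pf\|^2}{p!\,r^p}\le(1+o(1))\|f\|^2,\qquad|\langle\chi,\partial_if\rangle|\le C\|(N_i+1)^{1/2}\chi\|\,\|f\| .
\end{equation}
\end{lemma}
\begin{IEEEproof}
The map $f\mapsto\nabla_Sf=(\partial_lf)_{l\in S}$ is $O(S)$-equivariant, and $\partial_i$ commutes with $O(S_i)$. So $\partial_i=\partial_-+\partial_+$, where $\partial_\pm$ changes both $|\sigma|$ and the level by $\pm1$. On level $k$ we have $\|\partial_-\|\le\sqrt{r_1k}$ by hypothesis.

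Let $f$ have level $k$ and $O(S)$-types of size $q$, and put $g=\partial_+f$. The entries of $ge_i$ have types of size $q+1$, while $\nabla_Sf$ has total types of size $q$. Where both conditions hold, the operator $\Omega_S$ of the group $O(S)$ is at least $s/2$, by \eqref{clusters}. Therefore \eqref{level} gives
\[
\|g\|^2=\langle ge_i,\nabla_Sf\rangle\le\frac2s\|\Omega_S(ge_i)\|\,\|\nabla_Sf\|\le C\sqrt{(k+1)D/s}\,\|g\|\,\|f\| .
\]
Different values of $q$ are orthogonal, so $\|\partial_+\|\le\epsilon\sqrt{k+1}$ on level $k$, with $\epsilon=o(1)$. The second bound in \eqref{osc} follows.

For the first bound, let $f_k$ be the component of $f$ of level $k$, and expand $\partial_i^p$ into words in $\partial_\pm$. Each word is dominated by the corresponding word in $\sqrt{r_1}\mathsf b$ and $\epsilon\mathsf b^\dagger$, where $\mathsf b,\mathsf b^\dagger$ are the ladder operators of the harmonic oscillator. Since $\langle0|e^{t(\sqrt{r_1}\mathsf b+\epsilon\mathsf b^\dagger)}|k\rangle=e^{\epsilon\sqrt{r_1}t^2/2}(t\sqrt{r_1})^k/\sqrt{k!}$, we obtain
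\[
\frac{\|E_i\partial_i^pf\|}{\sqrt{p!\,r^p}}\le\sum_{k+2j=p}\frac{\sqrt{p!/k!}}{j!}\Big(\frac{\epsilon\sqrt{r_1}}{2r}\Big)^j\Big(\frac{r_1}r\Big)^{k/2}\|f_k\|\le\sum_{k+2j=p}\Big(\frac{\epsilon\sqrt{r_1}}{r-r_1}\Big)^j\|f_k\| .
\]
The last step uses $p!/k!\le4^jj!^2\binom pk$ and $\binom pk(r_1/r)^k(1-r_1/r)^{2j}\le1$. Young's convolution inequality concludes the proof.
\end{IEEEproof}

\begin{lemma}[Scalar step]\label{lem:scalar}
Assume $\mathcal H(d,S\cup\{i\})$ for every site $i$. For $h\in V_d(S)^n$ and $\psi$ of low degree, up to errors $o(\|h\|+\|\psi\|)$,
\[
\sqrt{\bar m}\,\|\psi\|\le\|h+J\psi\|,\qquad\|\psi\|-\|\dv h\|\le\sqrt{\bar\gamma}\,\|h+J\psi\| .
\]
\end{lemma}
\begin{IEEEproof}
Normalize $\|\psi\|=1$. Let $\psi_i=E_i\EE_{X_i}\psi$ and $\alpha_i=\|\psi_i\|^2=1-\|\psi-\psi_i\|^2$. By \eqref{bern} and \eqref{level},
\begin{equation}\label{weak}
\sum_i\|(N_i+1)^{1/2}(\psi-\psi_i)\|^2\le CD .
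\end{equation}
Conditioning on $X_i=x$ and subtracting $x$ from $Y_i$ gives the problem with pinned set $S\cup\{i\}$, and preserves both degrees. So \eqref{osc} holds conditionally on $X_i$, for every $i$.

Define the polynomial $F_i(x)=\sqrt n\,\EE[\psi_i\,h_i(O,Y+(x-X_i)e_i)]$. Write $F_i(x)=\EE g_i(x+W)$, with $W\sim\mathcal N(0,1/r)$ and $g_i$ a polynomial. Then
\[
\EE\big(g_i(x+W)+\alpha_ix\big)^2=\big(F_i(x)+\alpha_ix\big)^2+\sum_{p\ge1}\frac{F_i^{(p)}(x)^2}{p!\,r^p}.
\]
In the norm conditional on $X_i=x$, we have $|F_i(x)+\alpha_ix|\le\|\sqrt nE_ih_i+x\psi_i\|$ and $|F_i^{(p)}(x)|\le\sqrt n\|E_i\partial_i^ph_i\|$. By \eqref{osc}, the series is at most $n\|(1-E_i)h_i\|^2+o(n\|h_i\|^2)$. Therefore
\[
\EE\big(g_i(X_i+W)+\alpha_iX_i\big)^2\le\|\sqrt nh_i+\psi_iX_i\|^2+o(n\|h_i\|^2).
\]
Let $I$ be an independent uniform site. Averaging over it, and using \eqref{weak} and the second bound in \eqref{osc}, we get
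\begin{gather*}
\|g_I(X_I+W)+X_I\|\le\|h+J\psi\|+o(1+\|h\|),\\
\EE g_I'(X_I+W)=n^{-1/2}\sum_i\langle\psi_i,\partial_ih_i\rangle=\langle\psi,\dv h\rangle+o(\|h\|).
\end{gather*}
The MMSE of $X_I$ given $(I,X_I+W)$ is at least $\bar m$, which proves the first claim. Now form the variable $\Theta$ of \eqref{Theta} for this channel. It satisfies $\EE\Theta^2\le\bar\gamma$ and $\EE\,\Theta(g_I+X_I)=\EE g'_I+1$. The Cauchy--Schwarz inequality proves the second claim.
\end{IEEEproof}

\subsection{The linear step}
\begin{lemma}[Induction]\label{lem:ind}
If $D/n$ is small enough, then $\mathcal H(d,S)$ holds whenever $d\le D$ and $|S|\le2\delta n-d$.
\end{lemma}
\begin{IEEEproof}
We use induction on $d$, the case $d<0$ being empty. Let $i\in S$, let $f\in V_d$ have level $k\ge1$, and put $b=n^{-1/2}(L_{il}f)_{l\le n}$. Parts (1) and (4) of Lemma~\ref{lem:rel}, with $B$ the indicator of $S_i$, together with \eqref{level}, give
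\begin{equation}\label{bnorm}
\|b\|^2=(1+o(1))k\|f\|^2 .
\end{equation}
In the rest of the proof, $\approx$ between variables means equality up to $o(\|b\|)$. In particular $Qb\approx0$. Since $X_i=0$, \eqref{chain} gives
\[
b=h-J\varphi,\qquad\varphi=\partial_if,\qquad h_l=n^{-1/2}\big(L^O_{il}f+Y_l\partial_if-Y_i\partial_lf\big)\in V_d .
\]
By Lemma~\ref{lem:rel}(5), $\|\varphi\|$ and $\|h\|$ are $O(\|b\|)$. Note that $\iota_+\chi=n^{-1/2}\chi Y-J\chi$ for every scalar $\chi$. Thus
\[
0\approx Qb\approx\big(Q^Oh-n^{-1/2}Y\dv h\big)+J(\dv h-\varphi).
\]
The first bracket lies in $V_d^n$, so Lemma~\ref{lem:rel}(5) gives $\varphi\approx\dv h\approx\iota_-^*h$.

Take $h_1\in V_{d-2}^n$ from Lemma~\ref{lem:descent}, so that $h_1\approx QAh+\iota_+\iota_-^*Ah$. Put $\psi=\dv h_1$ and $h_2=h_1-n^{-1/2}\psi Y\in V^n_{d-2}$. Lemma~\ref{lem:rel} and \eqref{bern} give
\[
\psi\approx\iota_-^*Ah,\qquad\dv h_2=-\tfrac1nY\cdot\nabla_Y\psi\approx0,\qquad h_2+J\psi=h_1-\iota_+\psi\approx QAh\approx QAb ,
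\]
where the last step uses $QAJ\approx QAQJ\approx0$. By induction, Lemma~\ref{lem:scalar} applies to $(h_2,\psi)$; if $d<2$, both are zero. It yields $\|\psi\|\le\sqrt{\bar\gamma}\|QAb\|+o(\|b\|)$.

Let $B=(I-\mathsf a)\Lambda^{-1/2}$. Then $\varphi\approx\iota_-^*Ah+\iota_B^*h\approx\psi+\iota_B^*b$. So there are a vector $v$ and a scalar $\chi$, of low degree and norm at most one, such that
\[
\|\varphi\|\le\big\langle\sqrt{\bar\gamma}\,AQv+\iota_B\chi,\;b\big\rangle+o(\|b\|).
\]
We have $QA^2Q\approx\tau(\mathsf a^2)Q$, $\iota_B^*\iota_B\approx\tau(B^2)$ and $QA\iota_B\approx0$. By \eqref{super}, the first argument of the inner product has squared norm at most $r_0+o(1)$. With \eqref{bnorm} we obtain $\|\partial_if\|^2\le(r_0+o(1))k\|f\|^2$. The error term is uniform in $d$ and $S$, so for small $D/n$ this is at most $r_1k\|f\|^2$.
\end{IEEEproof}

Proposition~\ref{prop:pinned} follows from Lemma~\ref{lem:ind} and the first bound of Lemma~\ref{lem:scalar}, applied with $\psi=1$ and $h=-f/\sqrt n$. The Appendix deduces Theorem~\ref{thm:haar} from it.

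\appendix
\subsection{Proof of Theorem~\ref{thm:haar}}
Choose $r$ with $\Psi(r)<r$ and $\mmse(r)>E_*-\varepsilon/2$, and let $D_0=\lfloor cn\rfloor$. Conditionally on its eigenvalues $t=(t_\mu)$, the matrix $R$ has the law of $O\tp\mathrm{diag}(t)O$ with $O$ Haar. We reduce to Proposition~\ref{prop:pinned} in three steps.

\emph{A better channel.} For small $\eta>0$, let $\Lambda=(\lambda\,\mathrm{diag}(t)+\eta I)^{-1}-\eta I$ and $K_O=O\tp\Lambda O$. With probability tending to one, the entries of $\Lambda$ lie in a fixed interval $[\kappa_-,\kappa_+]\subset(0,\infty)$. Let $Y'$ be $X$ plus Gaussian noise of covariance $K_O+\eta I=(\lambda R+\eta I)^{-1}$. Since $H(K_O+\eta I)H\tp\preceq I$, we can realize $Y$ as $HY'$ plus independent Gaussian noise. Averaging an estimator over that noise increases neither its degree nor its error. So it suffices to consider polynomials in $Y'$.

\emph{Pinning.} Choose a small $\delta$, and a large $b$ with $P_0(|x|>b)<\delta/2$. Reveal the set of sites with $|X_i|>b$. With probability tending to one, it can be completed by the smallest other indices to a set $S$ of size $\lceil\delta n\rceil+1$. Reveal $X_S$ and subtract it from $Y'$ and from the estimator. The other coordinates are i.i.d. with law $P_0$ conditioned on $[-b,b]$. The MMSE of this law at $r$ tends to $\mmse(r)$ as $b\to\infty$. Let $\mathsf a$ be $\mathrm{diag}(a(t_\mu))$ minus its normalized trace. By \eqref{spec}, for suitable $\eta,\delta,b$ we have $\bar m>E_*-\varepsilon/2$, and \eqref{super} holds with a fixed $r_0<r$ with probability tending to one.

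\emph{Smoothing in $O$.} For noise of covariance $K$, describe a polynomial estimator $f$ by $F(x)=\EE f(x+K^{1/2}Z)$. Conversely, $f=\exp(-\frac12\tr(K\nabla^2))F$. The Hermite expansion shows that the second moment and the squared error of $f$ are
\[
|F|_K^2=\sum_{p\ge0}\frac{\EE\langle\nabla^pF(X),K^{\otimes p}\nabla^pF(X)\rangle}{p!},\qquad\mathrm{err}(K,F)^2=\EE|F(X)-X|^2+|F|_K^2-\EE|F(X)|^2 .
\]
Thus $\mathrm{err}(K,F)$ increases with $K$ and is convex in $F$. For $K\preceq\kappa_+I$ it is $1$-Lipschitz in the norm $|\cdot|_{\kappa_+I}$. Let $F_O$ be the unique minimizer of $\mathrm{err}(K_O+\eta I,\cdot)$ in degree $D_0$. It corresponds to an orthogonal projection of $X$, so $|F_O|_{\kappa_+I}\le(\kappa_+/\kappa_-)^{D_0/2}b\sqrt n$.

Let $U$ be Brownian motion on $SO(n)$ with generator $-\Delta/n$, started at $I$ and stopped at a small fixed time $\theta$. For a unit vector $v$, the process $v\tp Uv$ has drift at least $-1$ and quadratic variation at most $2\theta/n$. Hence $|Uv-v|^2\le2\theta+8\sqrt\theta$ except with probability $e^{-4n}$. A union bound over a $\frac12$-net of size $5^n$ shows that, for small $\theta$, we have $K_O\preceq K_{OU}+\eta I$ except with probability $e^{-2n}$. Put $\bar F_O=\EE_UF_{OU}$. By convexity and monotonicity,
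\[
\|\mathrm{err}(K_O,\bar F_O)\|_{L^2(dO)}\le\|\mathrm{err}(K_O+\eta I,F_O)\|_{L^2(dO)}+e^{CD_0-2n}\sqrt n .
\]
Now discard from $O\mapsto\bar F_O$ the eigenspaces of $\Delta$ with eigenvalue at least $nd/2$. This changes the left side by at most $e^{CD_0-\theta d/2}\sqrt n$. For $d=C'D_0$ with $C'$ large, and for small $c$, both errors are $o(\sqrt n)$.

The truncated map is a polynomial of degree at most $d$ in $O$. Indeed, on $SO(n)$ the Casimir eigenvalue for a highest weight $\sigma$ is $\sum_j\sigma_j(\sigma_j+n-2j)\ge\frac n2\sum_j|\sigma_j|$, by Chebyshev's sum inequality. So the map agrees with such a polynomial on $SO(n)$. The map is invariant under sign changes of the rows of $O$. Average the polynomial over the sign changes of determinant one. As $d<n$, the remaining monomials have even degree in every row, so the agreement extends to $O(n)$.

The corresponding estimator for noise covariance $K_O$ has degree at most $D=d+D_0$ in each of $O$ and $Y$. By Proposition~\ref{prop:pinned}, its error is at least $\bar m-\varepsilon/2$ when $c$ is small. This proves the theorem.

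\subsection{Proof of Proposition~\ref{prop:upper}}
(1) We may again assume sign-invariance. Starting from $x^0=\EE X$, consider the iteration
\[
v^k=x^k+q_k(R)H\tp(Y-Hx^k),\qquad x^{k+1}=g_k(v^k),
\]
where $q_k$ is a polynomial with $\int\lambda tq_k\,d\nu=1$ and $g_k$ acts entrywise. With $G$ standard Gaussian, put $e_0=\mathrm{Var}(X_1)$ and
\[
\sigma_k^2=\int\big[(1-\lambda tq_k)^2e_k+\lambda tq_k^2\big]d\nu,\qquad e_{k+1}=\EE\big(g_k(X_1+\sigma_kG)-X_1\big)^2 .
\]
We use the state evolution theorem \cite{VAMP,Takeuchi} in the following form. Suppose that $R$ has Haar eigenvectors and that the $g_k$ are Lipschitz with $\EE g_k'(X_1+\sigma_kG)=0$. Then the empirical law of $(X_i,v_i^k)_{i\le n}$ converges in probability, with its second moments, to the law of $(X_1,X_1+\sigma_kG)$.

Now let the $g_k$ be fixed polynomials satisfying the same constraint. We argue as in \cite{DLS,WZF}. Expand a joint moment of $(X_i,v_i^k)$, average over $X$, $Z$ and the signs, and remove distinctness constraints by M\"obius inversion. The result is a fixed linear combination of sums over all labellings of connected rooted multigraphs. These multigraphs have even degrees, and their edges carry polynomials in $R$.

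On events of probability tending to one, each such sum has a limit that depends only on $\nu$, uniformly in $i$. This follows by induction on the number $e$ of edges. Split each matrix as $\tau(B)I+B^\circ$. A scalar part lowers $e$, and so does summing out a non-root node of degree two. If neither is present and $e\geq1$, there are $V\le(e-1)/2$ non-root nodes, and the sum is at most $n^{V-e/2+o(1)}\to0$.

So all moments are bounded, and their limits are those of the Haar case. In that case, clip the argument of $g_k$ at $\pm b_k$ and subtract a linear term to restore the constraint. The resulting Lipschitz function $\tilde g_k$ satisfies
\[
|x^{k+1}-\tilde x^{k+1}|\le|(g_k-\tilde g_k)(v^k)|+\mathrm{Lip}(\tilde g_k)\,|v^k-\tilde v^k| .
\]
Let $b_0,b_1,\dots$ tend to infinity in this order. The moment bounds then extend state evolution to the polynomial iteration, with convergence in mean.

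If $e_k=1/\gamma(r)$, the choice $q_k\propto1/(\lambda t+\gamma(r))$ gives $\sigma_k^{-2}=\Psi(r)$. If $\sigma_k^{-2}=r$, the function of $X_1+W$ given by $g_k=X_1-\Theta/\gamma(r)$ satisfies the constraint and gives $e_{k+1}=1/\gamma(r)$, by \eqref{Theta}. Both choices can be approximated in $L^2$ by polynomials satisfying the constraints, since $\nu$ has compact support and $P_0$ is sub-Gaussian. Hence $\sigma_k^{-2}$ can be made arbitrarily close to the $(k+1)$-th iterate of $\Psi$ at $0$, which tends to $r_{\rm alg}$. Applying to $v^k$ a polynomial approximation of the scalar posterior mean proves the claim.

(2) Let $f$ be the posterior mean at $\lambda'$, so that $|f|\le C\sqrt n$. Put $\varrho=\sqrt{\lambda'/\lambda}$ and $g(y)=\EE f(\varrho y+\sqrt{1-\varrho^2}Z')$, with $Z'$ standard Gaussian. By Jensen's inequality, the error of $g(Y)$ is at most the Bayes error at $\lambda'$.

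Let $g^{>D}$ be the part of the Hermite expansion of $g$ above degree $D$. By Gaussian hypercontractivity, its $L^q$ norm under $\mathcal N(0,I)$ is at most $C\varrho^{D/2}\sqrt n$, where $q=1+1/\varrho>2$. Since $|HX|^2\le Cn$ with probability tending to one, H\"older's inequality gives $\EE[|g^{>D}(Y)|^2\,|\,\Phi]\le e^{Cn}\varrho^D$ on that event. This tends to zero when $D$ is a large multiple of $n$. The polynomial $g-g^{>D}$ therefore has the stated error.

\end{document}
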